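\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[textwidth=155mm,textheight=225mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S}
\newcommand{\Tn}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SO}{\operatorname{SO}}

\title{Matched Assemblies and\\ Nonunique Tangent Cones at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

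\begin{document}
\maketitle

\begin{abstract}
We construct a smooth, properly embedded minimal submanifold of Euclidean space that has Euclidean volume growth and uncountably many tangent cones at infinity. All of these cones have multiplicity one. The construction starts from a weighted assembly whose matched coefficients form a circle. The resulting minimal links are singular, and their resolutions form a spiral that accumulates on this circle. The cross-sections of our submanifold follow the spiral as the radius grows.
\end{abstract}

\section{Introduction}

Let $\Sigma^n\subset\R^N$ be a proper minimal submanifold with Euclidean volume growth, meaning that $\operatorname{Vol}(\Sigma\cap B_R)\le CR^n$ for all $R$. By monotonicity, every sequence $R_i^{-1}\Sigma$ with $R_i\to\infty$ has a subsequence converging as varifolds to a cone, called a tangent cone at infinity. It is a long-standing question whether this cone can depend on the sequence.

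\paragraph{The uniqueness problem.}
Simon \cite{Simon83,Simon85} proved uniqueness when one tangent cone has multiplicity one and smooth link. This removed the integrability hypothesis in the work of Allard and Almgren \cite{AA}; see \cite{DZ} for a recent integrability result. For singular links, uniqueness theorems at points or at infinity cover special cones, notably certain cylinders \cite{CL,Simon94,Sz}. Meeks conjectured uniqueness at infinity for properly embedded minimal surfaces in $\R^3$ with quadratic area growth; see \cite{MW}.

The counterexamples known to us concern other classes. Hutchinson--Meier \cite{HM} and Kol\'a\v r \cite{Kolar} found stationary varifolds with nonunique tangents, but these varifolds are not integral. White \cite{White} found harmonic maps with nonunique tangent maps, for a smooth target that is not analytic. We show that uniqueness at infinity fails for smooth minimal submanifolds of flat space.

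\begin{thmA}[Nonuniqueness at infinity]
For some $n$ and $N$, there is a smooth, connected, properly embedded minimal submanifold $\Sigma^n\subset\R^N$ without boundary that has Euclidean volume growth and uncountably many tangent cones at infinity. Each of these cones has multiplicity one.
\end{thmA}

Thus smoothness of the link cannot be dropped from Simon's theorem at infinity. Products with Euclidean spaces give examples in every larger dimension. We also determine all tangent cones of the example.

\begin{thmB}[The circle of tangent cones]
We can take $\Sigma$ diffeomorphic to $\Sn^5\times\SO(3)\times\Tn^{D-8}\times\R^{D+1}$ for an integer $D$. There are a continuous family of cones $C_\theta$, $\theta\in\R/4\pi\mathbb Z$, pairwise distinct for $0\le\theta<2\pi$, and a continuous increasing function $\Theta(R)$, comparable to $\log\log R$ for large $R$, such that
$$
R_i^{-1}\Sigma\longrightarrow C_\theta
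\qquad\text{whenever }R_i\to\infty\text{ and }\Theta(R_i)\to\theta\pmod{4\pi}.
$$
\end{thmB}

\begin{remark}
The dimension and codimension are large, and we do not compute them. The theorems do not address tangent cones at finite singular points, area minimizers, hypersurfaces, or Meeks' conjecture.
\end{remark}

\paragraph{Matched coefficients.}
Our starting point is Zhang's matching principle \cite{Zhang}. Blocks defined on a common source are tensored with auxiliary eigenmaps, which turns minimality into a weighted problem; see also \cite{HL,ZhangMMP}. The logarithm of the weighted density is concave in the squared coefficients. The matched coefficients are its maximizers, and they all induce the same metric \cite[Theorem~2.1]{Zhang}.

We exploit the case in which the maximizer is not unique. An auxiliary factor $\SO(3)$ makes the matched set a circle. Auxiliary tori then let us prescribe the Hessian of the weight in certain transverse directions. We obtain a circle of minimal links $Y_\theta$ with equal areas and different Jacobi operators.

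\paragraph{A spiral of resolutions.}
Each $Y_\theta$ has singularities modeled on the unstable cone over $\Sn^2\times\Sn^2$. As in Hsiang's construction of minimal hyperspheres \cite{Hsiang}, they can be resolved at a scale $\eps$ when $\log\eps$ matches the phase of an oscillating Jacobi field. We arrange that this phase increases strictly along the circle. The resolved links then form a spiral, with $\eps\to0$ as $\theta\to\infty$, and their area increases along it. This spiral plays the part of the nonanalytic potential in \cite{White}.

Once in each period of the Jacobi operators, an additional eigenvalue crosses zero. Its eigenfunction decouples from the singularity, much as at the collapse of a Fano resonance \cite{Fano}. The crossing has the direction for which the radial equation remains solvable.

In \S~\ref{sec:ass} we define the assembly and study its Jacobi fields. The spiral is built in \S~\ref{sec:links}, and \S~\ref{sec:pde} turns it into a minimal submanifold. Appendix~\ref{app} contains the estimates for the profile equation.

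\section{A weighted assembly}\label{sec:ass}

For a positive weight $W$, the weighted mean curvature of a submanifold is $H=\vec H-(\nabla\log W)^\perp$, and the submanifold is $W$-minimal if $H=0$. We write $\Delta_W=W^{-1}\operatorname{div}(W\nabla\,\cdot)$. In Euclidean space, an immersion $X$ is $W$-minimal exactly when $\Delta_WX=(\nabla\log W)(X)$.

\subsection{Tensor realization}

Let $\one=(1,1,1)$ and $\Pi=\one^\perp\subset\R^3$. We write points of $V=\R^3\oplus\R^3\oplus\R\oplus\R^6\oplus\Pi$ as $X=(\xi_+,\xi_-,x,w,z)$, with $w=(w_j^\pm)_{j=1,2,3}$. The ten \emph{blocks} are $\xi_\pm$, $x$, $w_j^\pm$ and $z$. With indices modulo three, put $P=(w,z)$ and
\begin{gather*}
y=|\xi_+|^2-|\xi_-|^2,\qquad t_j=(w_j^+)^2+(w_j^-)^2,\qquad d_j=(w_j^+)^2-(w_j^-)^2,\\
q_j=|w|^2+3t_j+2(z_{j+1}-z_{j+2})^2 .
\end{gather*}
Note that $q_1+q_2+q_3=6|P|^2$. Let $V^\circ$ be the set where $z\ne0$ and all $w_j^\pm>0$.

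Let $\varphi_0,\ldots,\varphi_l$ be linear combinations of the squared norms of the blocks, with rational coefficients in $(-1,1)$. Assume that
\begin{equation}\label{eq:star}
\text{in each $\varphi_i$, every coefficient equals that of $z$ or of some $w_j^\pm$.}
\end{equation}
We set
\begin{equation}\label{eq:W}
W=(q_1q_2q_3)^{1/2}\prod_{i=0}^l\bigl(|X|^4-\varphi_i^2\bigr)^2,\qquad D=5+\deg W=8(l+2).
\end{equation}
The next statement adapts \cite[Proposition~2.2]{Zhang}.

\begin{proposition}[Realization]\label{prop:real}
There is an injective immersion of $V^\circ\times\R^{D+1}\times\SO(3)\times\Tn^{D-8}$ into a Euclidean space that preserves the $\R^{D+1}$ coordinate and the norm of each block. For any submanifold $\Sigma_0\subset V^\circ\times\R^{D+1}$, the induced volume form on $\Sigma_0\times\SO(3)\times\Tn^{D-8}$ is a constant multiple of $W$ times the product volume form. If $\Sigma_0$ is $W$-minimal, the image of this product is minimal.
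\end{proposition}

\begin{proof}
Define $\Psi(u)=24^{-1/2}(e^{\ii m\cdot u})_m$ on $\Tn^4$, where $m\in\mathbb Z^4$ and $|m|^2=2$. Then $\Delta\Psi=-2\Psi$, and $\Psi$ induces $\frac12du^2$. For each integer $k\ge1$, fix a quaternion $a_k$ with integer entries and $|a_k|^2=k$.

Rescale the $2(l+1)$ forms $|X|^2\pm\varphi_i$ to have positive integer coefficients, and give each resulting form $Q$ a variable $u_Q\in\Tn^4$. For every $Q$, tensor each block with $\Psi(a_ku_Q)$, where $k$ is its coefficient in $Q$. For $\gamma\in\SO(3)$, we also replace
$$
z\ \text{ by }\ \gamma\diag(z)\gamma^T,\qquad w_j^\pm\ \text{ by }\ w_j^\pm\gamma E_j\gamma^T,\qquad
E_j=\tfrac1{\sqrt2}(e_{j+1}e_{j+2}^T+e_{j+2}e_{j+1}^T).
$$
For fixed $(\gamma,u)$, the resulting map is a linear isometric inclusion of $V\times\R^{D+1}$.

Let $\Omega_j$ generate the rotations about $e_j$, with dual coframe $\sigma_j$. Under conjugation, $\Omega_j^2E_j=-4E_j$ and $\Omega_j^2E_k=-E_k$ for $k\ne j$. Also $\Omega_j^2$ preserves diagonal matrices, and $|\Omega_j\diag(z)|^2=2(z_{j+1}-z_{j+2})^2$. In each block the three vectors obtained by applying $\Omega_j$ are orthogonal to each other and to the block. Hence the induced metric is
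$$
g_{\Sigma_0}+\sum_jq_j\sigma_j^2+\sum_Q\tfrac12Q\,du_Q^2 .
$$
This gives the volume form. The Laplacian of the map is the image of $\Delta_WX-\nabla\log W$ under the linear inclusion, which proves minimality.

Suppose that two points have the same image. Three of the vectors $m$ sum to zero, so $\Psi(u)=-\Psi(u')$ never holds. The torus factors of the nonzero blocks $w_j^\pm,z$ therefore agree. By \eqref{eq:star}, all torus factors agree, and then so do the remaining factors. A rotation fixing every $E_j$ is the identity. Thus the two points differ by an element of a fixed finite subgroup of the torus. We divide by this subgroup.
\end{proof}

\subsection{A circle of matched coefficients}

Fix a small rational $\zeta>0$. Define $P_\theta=(w,z)$ by
$$
z_j=\sqrt{\tfrac{2\zeta}3}\,\sin\bigl(\tfrac\theta2-\tfrac{2\pi j}3\bigr),\qquad
w_j^\pm=\sqrt{\tfrac12t_j(\theta)},\qquad
t_j(\theta)=\tfrac18-\tfrac\zeta3-\tfrac{2\zeta}3\cos\bigl(\theta+\tfrac{2\pi j}3\bigr).
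$$
On this circle $|z|^2=\zeta$, $|P|^2=\frac38$ and $q_j=\frac34$. Put $\dot P_\theta=\partial_\theta P_\theta$ and
\begin{gather*}
A(\theta)=\diag\Bigl(\frac1{4t_j(\theta)}\Bigr),\qquad \ba=(0,1,-1),\qquad\bb=(2,-1,-1),\\
\mathcal Q(y,d)=5A(0)(d,d)+(\one\cdot d)^2+\zeta\,(y^2+2y\,\ba\cdot d).
\end{gather*}
The form $\mathcal Q-\zeta(y+\ba\cdot d)^2$ depends only on $d$, and is rational and positive definite. Every positive rational number is a sum of squares of arbitrarily small rational numbers. We can therefore choose
$$
\varphi_0=|z|^2-\zeta|X|^2,\qquad \sum_{i\ge1}\varphi_i^2=\tfrac25\mathcal Q,
$$
where each $\varphi_i$, $i\ge1$, is either a multiple of $y+\ba\cdot d$ or a linear form in $d$. Then \eqref{eq:star} holds. By appending a zero form if necessary, we also arrange that
\begin{equation}\label{eq:nonres}
2D\ne\tfrac85j(j+4)\qquad\text{for every even }j\ge0.
\end{equation}

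The involution $\sigma$ that exchanges $\xi_+$ with $\xi_-$ and each $w_j^+$ with $w_j^-$ preserves $W$. We split $P=P^e+P^o$ into its even and odd parts under $\sigma$. Let $\iota$ be the composition of $\sigma$ with $x\mapsto-x$. From now on, \emph{invariant} refers to the group generated by $\iota$ and by $\operatorname O(3)\times\operatorname O(3)$ acting on $(\xi_+,\xi_-)$.

On the unit sphere $\Sn(V)$, write $R^2=1-|P|^2$ and
$$
(|\xi_+|,|\xi_-|,x)=R\bigl(\sin s\cos(\tfrac\pi4-\alpha),\ \sin s\sin(\tfrac\pi4-\alpha),\ \cos s\bigr).
$$
Then $y=R^2\sin^2s\sin2\alpha$, and $g=\log(R^5W)$ is a function of $(y,P)$. A profile curve $(\alpha(s),P(s))$ generates a five-dimensional submanifold. Up to a constant factor, its weighted area is
\begin{equation}\label{eq:area}
\int e^g\sin^4s\,\cos^22\alpha\,\bigl(1+\alpha'^2\sin^2s+G(P',P')\bigr)^{1/2}ds,\qquad G=\frac{|dP|^2+dR^2}{R^2}.
\end{equation}
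Let $Y_\theta=\{\alpha=0,\ P=P_\theta\}$. This is the suspension of $\Sn^2\times\Sn^2$ in a sphere of squared radius $\frac58$. It is singular at the poles $s=0,\pi$.

Let $e$ be the odd vector with $w_j^\pm$ components $\pm\bb_j/\sqrt{8t_j(0)}$. At $P_0$ we have $\partial_ed=\bb$, and $\langle P,e\rangle=A(0)(d,\bb)$ to first order. We shall use the Killing field
$$
K=xe-\langle P,e\rangle\partial_x .
$$

\begin{lemma}[Matching]\label{lem:match}
\begin{enumerate}
\item[(i)] The points $(0,P_\theta)$ are critical for $g$, so each $Y_\theta$ is $W$-minimal in $\Sn(V)$. On even vectors, $-\operatorname{Hess}g$ has kernel $\R\dot P_\theta$, and its eigenvalues relative to $G$ lie in $[0,12)$.
\item[(ii)] On $\Sn(V)$ we have $K\log W=x\,\kappa(y,P)$, where $\kappa$ is odd under $\sigma$, $d\kappa(0,P_0)=0$, and
$\partial_e\kappa(0,P_\theta)=8\theta A'(0)(\bb,\bb)+O(\theta^2)$.
\end{enumerate}
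\end{lemma}

\begin{proof}
Let $Q$ range over the quadratic forms $|\xi_+|^2+|\xi_-|^2+x^2,q_1,q_2,q_3$, with exponents $k_Q=5,1,1,1$. On the sphere,
$g=\sum_Q\frac{k_Q}2\log Q+2\sum_i\log(1-\varphi_i^2)$.
At $X\in Y_\theta$, every $\varphi_i$ vanishes and we have the matching identity
$$
\sum_Qk_Q\frac{Q(U)}{Q(X)}=8|U|^2\qquad(U\in V).
$$
Hence $X$ is critical. Along a great circle with even unit velocity $U$, the second derivative of $g$ is
$$
-2\sum_Qk_Q\Bigl(\frac{Q(X,U)}{Q(X)}\Bigr)^2-16\langle z,U\rangle^2 .
$$
By Cauchy--Schwarz it lies in $[-16(1+\zeta),0]$. It vanishes only when $dq_j(U)=d|z|^2(U)=0$ for all $j$. Multiplication by $R^2=\frac58$ gives (i).

For (ii), we have $\kappa=\partial_e(g-5\log R)$. At $(0,P_0)$, the $q_j$ contribute $8\langle P,e\rangle$ to its linear part. Since $\bb$ is orthogonal to $\one$ and $\ba$, the $\varphi_i$ contribute $-8A(0)(d,\bb)$. These terms cancel. Finally, $\partial_e\kappa(0,P_\theta)=8|e|^2-\frac85\mathcal Q(0,\bb^\theta)$ with $\bb^\theta_j=\bb_j\sqrt{t_j(\theta)/t_j(0)}$. We expand this at $\theta=0$.
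\end{proof}

\subsection{The winding of the odd Jacobi fields}

Put $\Delta_sf=\sin^{-4}s\,(f'\sin^4s)'$ and $\Lambda\alpha=\sin^{-4}s\,(\alpha'\sin^6s)'+8\alpha$. The eigenvalues of $-\Delta_s$ on bounded functions are $j(j+4)$. Here $j$ is even for the Neumann condition at $\frac\pi2$, and odd for the Dirichlet condition.

In the odd variables $(\alpha,d)$, the second variation of \eqref{eq:area} at $Y_\theta$ is a positive multiple of
$$
\int\Bigl(\tfrac58(\alpha'^2\sin^2s-8\alpha^2)+A(\theta)(d',d')-\mathcal Q(y,d)\Bigr)\sin^4s\,ds,\qquad y=\tfrac54\alpha\sin^2s .
$$
The odd Jacobi system is therefore
\begin{equation}\label{eq:odd}
\begin{aligned}
\Lambda\alpha+2\zeta(y+\ba\cdot d)\sin^2s&=0,\\
A(\theta)\Delta_sd+5A(0)d+(\one\cdot d)\one+\zeta y\ba&=0 .
\end{aligned}
\end{equation}
We call a solution \emph{admissible} if $d$ is bounded near $s=0$. Variation of constants at this regular singular point gives the differentiable expansions
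$$
\alpha=\operatorname{Re}\bigl(\fa\,s^{-5/2+\ii\omega}\bigr)+O(s^{-1/2}),\qquad d=d(0)+O(s^{3/2}),\qquad\omega=\tfrac{\sqrt7}2 .
$$
Admissible solutions are parametrized by $(\fa,d(0))\in\mathbb C\times\R^3$, smoothly in $\theta$ and $\zeta$. We call $\fa$ the \emph{amplitude}. Define
\begin{equation}\label{eq:T}
T_\theta(\alpha,d)=\Bigl(\alpha,\ A(\theta)(d,\one),\ \frac{A(\theta)(d,\ba)}\zeta,\ \frac{A(\theta)(d,\bb)}{\zeta\sin(\theta/2)}\Bigr)\Big|_{s=\pi/2}.
\end{equation}

\begin{proposition}[Monotone phase]\label{prop:phase}
For small $\zeta>0$, we have $A'(0)(\bb,\bb)<0$, and $T_\theta$ extends smoothly to all $\theta$ as a surjection from the admissible solutions onto $\R^4$. Its kernel is spanned by a solution $(\alpha_\theta,d_\theta)$ of amplitude $e^{\ii\psi(\theta)}$, where $\psi:\R\to\R$ is smooth and
\begin{equation}\label{eq:phase}
\tfrac58\omega\,\psi'(\theta)=\int_0^{\pi/2}A'(\theta)(d_\theta',d_\theta')\sin^4s\,ds>0 .
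\end{equation}
The admissible solutions vanishing at $\frac\pi2$ are spanned by $(\alpha_\theta,d_\theta)$, together with $(0,\bb\cos s)$ when $\theta\in2\pi\mathbb Z$.
\end{proposition}

\begin{proof}
\emph{Step 1: division.}
Write $A(\theta)-A(0)=2\zeta\sin(\theta/2)B(\theta)$. The matrix $B$ is smooth in $(\theta,\zeta)$, and at $\zeta=0$ it equals
$$
B_0(\theta)=-\tfrac{32}3\diag\bigl(\sin(\tfrac\theta2+\tfrac{2\pi j}3)\bigr).
$$
Since $B_0(0)$ is a positive multiple of $\diag(-1,1,0)$, we have $B_0(0)(\ba,\ba)>0>B_0(0)(\bb,\bb)$. This gives the sign of $A'(0)(\bb,\bb)$.

Let $\bar f=\int_0^{\pi/2}f\cos s\sin^4s\,ds$. Testing the second equation in \eqref{eq:odd} against $\cos s$ gives
$$
A(\theta)d(\tfrac\pi2)=10\zeta\sin\tfrac\theta2\,B\bar d-(\one\cdot\bar d)\one-\zeta\bar y\ba .
$$
The last two components of $T_\theta$ are thus $10\sin\frac\theta2\,B(\bar d,\ba)-2\bar y$ and $10B(\bar d,\bb)$. They are smooth for all $\theta$, also at $\zeta=0$.

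\emph{Step 2: the kernel at $\zeta=0$.}
Let $\Lambda\alpha_*=0$, with $\alpha_*(\frac\pi2)=0$ and $\alpha_*'(\frac\pi2)=-1$. Put $I_k=\overline{\alpha_*\sin^ks}$. Testing against $\sin^ks\cos s$, we find
$$
(k^2+5k+8)I_k=(k+1)(k+7)I_{k+2}\qquad(k\ge0).
$$
For large $k$ the integral concentrates near $\frac\pi2$ and is positive. Hence $I_2>0$.

At $\zeta=0$ we have $A=2I$. The $\one$ component of $d$ solves $\Delta_sf=-\frac{13}2f$, and $\frac{13}2$ is not an eigenvalue. The first two components of $T_\theta$ therefore vanish exactly when $\alpha=p\alpha_*$ and $d=\bv\cos s$, with $p\in\R$ and $\bv\in\Pi$.

Restriction to $\Pi$ is a homothety from traceless diagonal forms onto traceless forms on $\Pi$, because it is nonzero and $S_3$-equivariant. In an orthonormal basis of $\Pi$ starting with $\ba/|\ba|$, we thus have
$$
B_0(\theta)|_\Pi=c\,S(\tfrac\theta2+\phi),\qquad
S(\chi)=\begin{pmatrix}\cos\chi&\sin\chi\\ \sin\chi&-\cos\chi\end{pmatrix},
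$$
with constants $c>0$ and $\phi$ such that $\cos\phi>0$. The fourth component of $T_\theta$ vanishes when $\bv$ is a multiple of $\bv_\theta=S(\frac\theta2+\phi)\ba/|\ba|$. For $\bv=\bv_\theta$, the third gives $p=c'\sin\frac\theta2$ with $c'\ne0$, since $I_2\ne0$. So the kernel is a line, and $T_\theta$ is surjective. Moreover, $\zeta^{-1}A'(\theta)|_\Pi\to cS(\theta+\phi)$ as $\zeta\to0$, and
$$
S(\theta+\phi)(\bv_\theta,\bv_\theta)=\cos\phi>0 .
$$
By periodicity and compactness, surjectivity holds for small $\zeta$, and $\int A'(d',d')\sin^4s\,ds$ is positive on the kernel.

\emph{Step 3: the amplitude.}
Suppose that normalized kernel elements have zero amplitude along a sequence $\zeta\to0$. Testing the first equation in \eqref{eq:odd} against $\alpha_*$ gives $\int\alpha_*(y+\ba\cdot d)\sin^6s\,ds=0$. In the limit $p=0$, so $\sin\frac\theta2=0$, and the identity becomes $I_2\,\ba\cdot\bv_\theta=0$. This contradicts $\cos\phi>0$. Hence $\psi$ is well defined.

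Differentiate \eqref{eq:odd} in $\theta$ and apply Green's identity with $(\alpha_\theta,d_\theta)$. The only boundary term comes from $\alpha$ at $s=0$, and we get
$$
\int_0^{\pi/2}A'(d_\theta',d_\theta')\sin^4s\,ds
=\tfrac58\lim_{s\to0}s^6\bigl(\alpha_\theta'\,\partial_\theta\alpha_\theta-\alpha_\theta\,\partial_\theta\alpha_\theta'\bigr)=\tfrac58\omega\psi' .
$$
For $\theta\notin2\pi\mathbb Z$, vanishing at $\frac\pi2$ is equivalent to $T_\theta=0$. For $\theta\in2\pi\mathbb Z$, it is equivalent to the vanishing of the first three components. The solution space is then two-dimensional, and it contains $(0,\bb\cos s)$.
\end{proof}

We now fix $\zeta$, and with it $W$ and $D$. The symbols $\lesssim$ and $\asymp$ allow constants depending on these data.

\section{A spiral of almost minimal links}\label{sec:links}

We replace the poles of $Y_\theta$ by small caps. The resulting link is minimal up to a force along the circle and a much smaller error.

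\subsection{Shooting from a cap}

The \emph{cap} is the $\operatorname O(3)\times\operatorname O(3)$-invariant minimal hypersurface of $\R^6$ containing $\{|\xi_+|=1,\ \xi_-=0\}$; see \cite{Alencar,Hsiang}. With dots denoting derivatives in $\log|\xi|$, the quantity $E=\cos^22\alpha\,(1+\dot\alpha^2)^{-1/2}$ satisfies $\dot E=5E\dot\alpha^2$. Hence the profile is a graph over $|\xi|\ge1$, and $(\alpha,\dot\alpha)\to0$. This equilibrium is a focus, so
$$
\alpha=\operatorname{Re}\bigl(\fa_0|\xi|^{-5/2+\ii\omega}\bigr)+o(|\xi|^{-5/2}),\qquad\fa_0\ne0 .
$$

Let $p^o$ be an odd vector, $p^e$ an even vector, and $\lambda_0\in\R$, all in a fixed bounded set. Consider the critical profile for the modified weight
\begin{equation}\label{eq:mod}
W\exp\bigl(-\lambda\langle P,\dot P_\theta\rangle\bigr),\qquad\lambda=\eps^5\lambda_0,
\end{equation}
that leaves the wall $\alpha=\frac\pi4$ orthogonally at $s=\eps$ and $P=P_\theta+\eps^{5/2}p^o+\eps^5p^e$. It generates a smooth submanifold. We write $J=\Delta_W^\perp+\cdots$ for the Jacobi operator of $W$-weighted area in $\Sn(V)$. It is symmetric for the weighted $L^2$ product $(\cdot,\cdot)$.

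\begin{lemma}[Profile estimates]\label{lem:shoot}
For small $\eps$, the profile is a graph over $\eps\le s\le2$, and the following hold as $\eps\to0$.
\begin{enumerate}
\item[(a)] After magnification by $(R\eps)^{-1}$, the submanifold converges smoothly to the cap. Moreover,
$$
|\alpha|\lesssim(\eps/s)^{5/2},\qquad|P^o|\lesssim\eps^{5/2},\qquad|P^e-P_\theta|\lesssim\eps^5 .
$$
\item[(b)] On compact subsets of $(0,2]$, the pair $\eps^{-5/2}(\alpha,d)$ differs by $o(1)$ from the admissible solution with amplitude $\fa_0\eps^{-\ii\omega}$ and initial value $\partial_{p^o}d$. Likewise, $\eps^{-5}(P^e-P_\theta)$ differs by $o(1)$ from the bounded solution of
$$
G\Delta_sp=(\operatorname{Hess}g)p-\lambda_0\langle\dot P_\theta,\cdot\rangle+f,\qquad p(0)=p^e,
$$
where $f$ is quadratic in that admissible solution.
\item[(c)] Suppose that $\eps^{-\ii\omega}$ converges and that $\theta$ converges modulo $4\pi$. Let $u\ne0$ be smooth $\operatorname O(3)\times\operatorname O(3)$-invariant normal fields with $Ju=\mu u$ and $\mu\to0$. After rescaling and passing to a subsequence, $|u|\lesssim s^{-3/2}$ and $u$ converges to a nonzero Jacobi field of $Y_\theta$. Its even part is bounded. Its odd part is admissible, with amplitude in $\R\,(\frac52-\ii\omega)\fa_0\lim\eps^{-\ii\omega}$.
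\end{enumerate}
Statements (a) and (b) persist under differentiation in $\log s$, $\theta$, $\log\eps$, $p^o$, $p^e$ and $\lambda_0$. For $s\le2\eps$, derivatives are taken in the magnified parametrization by the cap.
\end{lemma}

The proof is given in Appendix~\ref{app}.

\subsection{Closing the links}

For a tensor $f$, let $[f]_k$ be its $C^{k,1/2}$ norm on the ball of radius $\eps$ about a point, with a term of order $j$ weighted by $\eps^j$. This is a function of the point. We let $\|f\|$ be the $L^2$ norm of $[f]_0$ over the link.

\begin{proposition}[The spiral]\label{prop:links}
For all large $\theta$, there are numbers $\eps(\theta),\lambda(\theta)>0$ and equivariant embeddings $F_\theta:\Sn^5\to\Sn(V)\cap V^\circ$, smooth in $\theta$, such that $Z=\partial_\theta F_\theta$ is normal to $L_\theta=F_\theta(\Sn^5)$ and the following hold.
\begin{enumerate}
\item[(i)] We have $-(\log\eps)'\asymp1$ and $\lambda\asymp\eps^5$.
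\item[(ii)] We have $|\partial_\theta^iF|\lesssim1$, and $|\nabla^j\partial_\theta^iF|\lesssim\eps^{1-j}$ for $j\ge1$. The normal injectivity radius of $L_\theta$ is at least a constant times $\eps$. As $k\to\infty$, the links $L_{\theta+4\pi k}$ converge to $Y_\theta$ with multiplicity one, as varifolds and smoothly away from the poles, locally uniformly in $\theta$.
\item[(iii)] The weighted mean curvature $H_\theta$ of $L_\theta$ in $\Sn(V)$ satisfies $[H_\theta]_1\lesssim\eps^5$ and
$$
\|H_\theta+\lambda Z\|\lesssim\eps^{15/2}.
$$
Also $\|Z-\dot P_\theta\|\lesssim\eps^{5/2}$ and $\|JZ\|=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A profile joins its image under $\iota$ smoothly if $(P^e)'=0$ and $(\alpha,d)=0$ at $s=\frac\pi2$. We satisfy all but one of these conditions exactly.

\emph{Step 1: the even conditions.}
Restrict $p^e$ to be $G$-orthogonal to $\dot P_\theta$. The first positive Neumann eigenvalue of $-\Delta_s$ is $12$. By Lemma~\ref{lem:match}(i), the map $(p^e,\lambda_0)\mapsto p'(\frac\pi2)$ in Lemma~\ref{lem:shoot}(b) is an affine isomorphism. The implicit function theorem solves $(P^e)'(\frac\pi2)=0$ for $(p^e,\lambda_0)$ as functions of $(\theta,\log\eps,p^o)$, bounded with all derivatives.

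\emph{Step 2: a flux identity.}
Put
$$
\Phi(\theta,\log\eps,p^o)=\eps^{-5/2}A(\theta)\bigl(d(\tfrac\pi2),\bb\bigr).
$$
The symmetry $z\mapsto-z$ shows that $\Phi$ is $2\pi$-periodic in $\theta$. Take $\theta=0$, and apply the first variation formula for the weight \eqref{eq:mod} to $K$ on $\{s\le\frac\pi2\}$. The boundary term is $\langle P(\frac\pi2),e\rangle$ times a factor bounded away from zero. Since $K\langle P,\dot P_0\rangle=0$, the interior term is the weighted integral of $x\kappa$. Lemma~\ref{lem:match}(ii) gives
$$
|\kappa|\lesssim(|y|+|P^o|)\bigl(y^2+|P^o|^2+|P^e-P_0|\bigr)\lesssim\eps^{15/2}s^{-3/2}.
$$
We also have $\langle P,e\rangle=A(0)(d,\bb)+O(\eps^{15/2})$. Therefore
\begin{equation}\label{eq:flux}
\Phi(0,\log\eps,p^o)=O(\eps^5),
\end{equation}
and the same bound holds for its derivatives.

\emph{Step 3: the odd conditions.}
We impose the vanishing of the first three components of \eqref{eq:T} on $\eps^{-5/2}(\alpha,d)$, together with
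$$
\frac{\Phi(\theta,\log\eps,p^o)-\Phi(0,\log\eps,p^o)}{\zeta\sin(\theta/2)}=0 .
$$
These four equations are smooth for all $\theta$. Up to $o(1)$ with all derivatives, they say that $T_\theta$ annihilates the admissible solution of Lemma~\ref{lem:shoot}(b). By Proposition~\ref{prop:phase}, the limiting equations have a solution with $\omega\log\eps=\arg\fa_0-\psi(\theta)$.

This solution is nondegenerate in $(\log\eps,p^o)$. Indeed, varying $\log\eps$ changes the amplitude in the direction $\ii e^{\ii\psi}$, whereas nonzero elements of $\ker T_\theta$ have nonzero amplitude in $\R e^{\ii\psi}$. By periodicity, the nondegeneracy is uniform and $\psi'\asymp1$. For all large $\theta$, the implicit function theorem thus gives a solution with
\begin{equation}\label{eq:eps}
\omega\log\eps(\theta)=\arg\fa_0-\psi(\theta)+o(1),
\end{equation}
where the error is small with all derivatives.

By \eqref{eq:flux}, the Cauchy data of this profile and of its image under $\iota$ differ by $O(\eps^{15/2})$ at $s=\frac\pi2$. Both curves solve the same regular equation there. We join them by a fixed symmetric cutoff. The joined curve runs from $\xi_-=0$ to $\xi_+=0$, so it generates an embedded sphere $L_\theta$, and
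\begin{equation}\label{eq:H}
H_\theta=-\lambda\dot P_\theta^\perp+O(\eps^{15/2})
\end{equation}
with all derivatives.

We parametrize the family with normal velocity. Lemma~\ref{lem:shoot}(a) gives (ii), and it gives $Z=\dot P_\theta+O(\eps^{5/2}s^{-3/2})$ on the half $s\le\frac\pi2$. The function $s^{-3/2}$ is bounded in $L^2(L_\theta)$. Hence (iii) follows from \eqref{eq:H} and its $\theta$-derivative.

\emph{Step 4: the force.}
Near the circle, we use the coordinates $(q_1,q_2,q_3,|z|^2,d,\hat\theta)$ for $P$, where $\hat\theta$ is the angular coordinate of $z$ with $\hat\theta(P_\theta)=\theta$. Neither $R$ nor $g$ depends on $\hat\theta$. Along the circle, the odd part of $G$ is $\frac85A(\hat\theta)$.

Integrate the Euler--Lagrange equation for $\hat\theta$ from the wall to $s=\frac\pi2$. The boundary term at the wall is zero. At $\frac\pi2$ it is $O(|P^o|\,|P'|)=O(\eps^{10})$, because $P'$ is odd there. Lemma~\ref{lem:shoot} and dominated convergence give
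$$
\lambda_0|\dot P_\theta|^2\int_0^{\pi/2}\sin^4s\,ds
=\tfrac45|\fa_0|^2\int_0^{\pi/2}A'(\theta)(d_\theta',d_\theta')\sin^4s\,ds+o(1).
$$
Now \eqref{eq:phase} and \eqref{eq:eps} prove (i).
\end{proof}

\subsection{The small eigenvalues}

Let $\vartheta\in[-\pi,\pi)$ be the residue of $\theta$ modulo $2\pi$. On invariant normal fields of $L_\theta$, define
$$
\mathcal P_1u=(u,Z)Z,\qquad\mathcal P_2u=(u,Z)Z+(u,K^\perp)K^\perp .
$$
A family of operators has a \emph{gap} if their spectra avoid a fixed neighborhood of zero.

\begin{proposition}[Gaps and the crossing]\label{prop:gap}
There is $\eta_0>0$ with the following properties for large $\theta$.
\begin{enumerate}
\item[(i)] The operator $\Delta_W+2D$ has a gap on invariant functions. For each fixed $\eta>0$, the operator $J-\mathcal P_1$ has a gap when $|\vartheta|\ge\eta$. The operator $J-\mathcal P_2$ has a gap when $|\vartheta|\le\eta_0$.
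\item[(ii)] For $|\vartheta|\le\eta_0$, we have $[K^\perp]_0+[dK^\perp]_1\lesssim1$, $(Z,K^\perp)=o(1)$, and
$$
\|JK^\perp\|\lesssim|\vartheta|+\eps^{5/2},\qquad
\mu(\theta):=\frac{(JK^\perp,K^\perp)}{(K^\perp,K^\perp)}=\mu_1(\theta)\vartheta+O(\eps^{5/2}),
$$
where $\mu_1$ lies between two positive constants.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with (ii), working on the half $s\le\frac\pi2$. Lemma~\ref{lem:shoot}(a) gives $K^\perp=xe+O(\eps^{5/2}/s)$, with derivatives at scale $s$. This proves the first two claims. Since $K$ is a Killing field,
$$
JK^\perp=-\bigl(\nabla(K\log W)\bigr)^\perp+O(\eps^4),
$$
where the error comes from $H_\theta$. Each point of $L_\theta$ is within $O(\eps^{5/2}s^{-3/2})$ of $Y_\theta$. By Lemma~\ref{lem:match}(ii), on $Y_\theta$ we have
$$
\nabla(K\log W)=O(\vartheta),\qquad K(K\log W)=x^2\bigl(8\vartheta A'(0)(\bb,\bb)+O(\vartheta^2)\bigr).
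$$
The remaining claims follow because $A'(0)(\bb,\bb)<0$.

For (i), let $\theta\to\infty$ while converging modulo $4\pi$. Invariant eigenfunctions of $\Delta_W$ with bounded eigenvalues solve an ordinary differential equation. Normalize them to equal one at the wall and integrate outward. They converge to nonzero bounded Neumann eigenfunctions of $\frac85\Delta_s$. So \eqref{eq:nonres} gives the first gap.

Next take normalized invariant eigenfields of $J$ with eigenvalues tending to zero. By Lemma~\ref{lem:shoot}(c), a subsequence converges in $L^2$ to an invariant Jacobi field of $Y_\theta$. Its even part satisfies the Neumann condition, and is a multiple of $\dot P_\theta$ by Lemma~\ref{lem:match}(i). Its odd part vanishes at $\frac\pi2$, so its amplitude lies in $\R e^{\ii\psi}$. By \eqref{eq:eps}, the amplitude also lies in $\R(\frac52-\ii\omega)e^{\ii\psi}$. It is therefore zero. By Proposition~\ref{prop:phase}, the odd part vanishes unless $\vartheta\to0$, and in that case it is a multiple of $K$.

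If one of the last two gaps failed, there would be unit fields $u$ with $(J-\mathcal P_i)u\to0$, where $\vartheta\to0$ if $i=2$ and $\vartheta$ stays away from zero if $i=1$. Pairing with $Z$, and with $K^\perp$ if $i=2$, gives $\mathcal P_iu\to0$. Hence $Ju\to0$. Up to $o(1)$, the field $u$ is then a combination of eigenfields of the kind just described. At most two of these are orthonormal, and they are asymptotically in the range of $\mathcal P_i$. This contradicts $\mathcal P_iu\to0$.
\end{proof}

\section{A minimal submanifold that follows the spiral}\label{sec:pde}

We first fill in each link by a smooth profile. We then let $\theta$ increase with the radius at the rate that cancels the force $\lambda Z$, and correct the remaining error.

\subsection{Approximate solutions}

For $D\ge3$, there is a smooth minimal hypersurface $\{|v'|=f(|v|)\}$ of $\R^{D+1}\times\R^{D+1}$ with $f(0)=1$ and $f'\ge0$ that is smoothly asymptotic to the cone $|v'|=|v|$; see \cite{BDG,Vel}. We parametrize its profile as $(\rho,r)(\tau)=(|v'|,|v|)$, with $r(0)=0$ and $\rho'^2+r'^2=\rho^2$. Then $r/\rho\to1$, and $\rho'/\rho$ and $r'/r$ tend to $2^{-1/2}$.

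We regard $\tau$ as a radial function of $v\in\R^{D+1}$, and give $\R^{D+1}$ the metric $g_*=d\tau^2+(r/\rho)^2g_{\Sn^D}$. It has bounded geometry. Invariance now includes the rotations of $v$. If $\mathrm{II}$ is the second fundamental form of the hypersurface, put
$$
\beta=(D+1)\frac{\rho'}\rho+D\frac{r'}r,\qquad b=D+\rho^2|\mathrm{II}|^2 .
$$
The function $\beta$ has a positive lower bound. As $\tau\to\infty$, we have $\beta\to\beta_\infty=(2D+1)/\sqrt2$ and $b\to2D$.

For fixed $\theta$, the map $X_\theta(p,v)=(\rho F_\theta(p),v)$ induces $\rho^2(g_{L_\theta}+g_*)$. Since $5+\deg W=D$, its weighted mean curvature is $\rho^{-1}H_\theta$. Its normal fields are $u=U+\chi\nu$, where $U$ is normal to $L_\theta$ in $\Sn(V)$ and $\nu=\rho^{-1}(r'F_\theta,-\rho'v/r)$. The radial part of its weighted Laplacian is $\rho^{-2}(\partial_\tau^2+(\beta-2\rho'/\rho)\partial_\tau)$, which sends $\rho$ to $D/\rho$. Under an invariant variation $\rho u$, the linearization of $\rho$ times the weighted mean curvature is therefore
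\begin{equation}\label{eq:model}
\mathcal L_\theta u=(U''+\beta U'+JU)+\bigl(\chi''+\beta\chi'+(\Delta_W+b)\chi\bigr)\nu ,
\end{equation}
up to terms containing $H_\theta$ or its first derivative.

Fix a large $\theta_0\in\pi+2\pi\mathbb Z$. From now on, $o(1)$ refers to $\theta_0\to\infty$, uniformly in $\tau$. Put $\bar\eps(\tau)=(\eps(\theta_0)^{-5}+\tau)^{-1/5}$. For a Lipschitz function $h$ with
\begin{equation}\label{eq:h}
|h|+|h'|\le\bar\eps^{\,7},
\end{equation}
let $\theta(\tau)$ solve
\begin{equation}\label{eq:theta}
\theta''+\beta\theta'=\lambda(\theta)+h,\qquad\theta(0)=\theta_0,\qquad\theta'(0)=0 .
\end{equation}
As long as $|h|\le\lambda/2$, we have $0\le\theta'=o(1)$, so $\eps(\theta(\tau))$ varies slowly. Integrating \eqref{eq:theta} then gives
\begin{equation}\label{eq:speed}
\theta'\asymp\min(\tau,1)\,\eps^5,\qquad|\theta''|\lesssim\eps^5 .
\end{equation}
Hence $(\eps^{-5})'\asymp\min(\tau,1)$ and $\eps(\theta(\tau))\asymp\bar\eps(\tau)$. This improves the assumed bound on $h$, so these estimates hold for all $\tau$. In particular,
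\begin{equation}\label{eq:log}
\theta(\tau)\asymp\log\tau\qquad\text{for large }\tau .
\end{equation}

Any two such functions $\theta(\tau)$ differ by $O(1)$. We may therefore define $[\,\cdot\,]_k$ on $\Sn^5\times\R^{D+1}$ using the radius $\bar\eps$ and the metric $g_{L_{\theta(\tau)}}+g_*$ for $h=0$. Other choices of $h$ give uniformly equivalent norms. We write $\eps$ for $\bar\eps$ and set
$$
\{u\}=[u]_0+[du]_1 .
$$
All $L^2$ norms, including $\|\cdot\|$, are taken over $\Sn^5$ at fixed $\tau$.

For an equivariant map $u$ into $V\times\R^{D+1}$, consider the immersion
\begin{equation}\label{eq:X}
X_{\theta(\tau)}+\rho u .
\end{equation}
Let $\mathcal H(h,u)$ be $\rho$ times its weighted mean curvature, projected at each point onto the normal space of the map $X_\theta$ with $\theta$ frozen at $\theta(\tau)$. When $\{u\}$ is small, \eqref{eq:X} is $W$-minimal exactly when $\mathcal H=0$. Let $\mathcal D_h$ be the derivative of $\mathcal H(h,\cdot)$ at zero.

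The mean curvature is affine in the second derivatives of the immersion, with coefficients smooth in its first jet. The second derivatives of $F_\theta$ are $O(\eps^{-1})$. By \eqref{eq:model}, the terms of $\mathcal H(h,0)$ of order at most one in $(\theta',\theta'')$ are $H_\theta+(\theta''+\beta\theta')Z$, and all other terms are $O(\eps^9)$. Taylor's formula and \eqref{eq:theta} give
\begin{equation}\label{eq:taylor}
\bigl[\mathcal H(h,u)-(H_\theta+\lambda Z)-hZ-\mathcal D_hu\bigr]_0\lesssim\eps^9+\eps^{-1}\{u\}^2 .
\end{equation}
Similarly, if $u$ is normal to $X_{\theta_1}$ and $|\theta(\tau)-\theta_1|\le\eps^3$, then
\begin{equation}\label{eq:freeze}
[\mathcal D_hu-\mathcal L_{\theta_1}u]_0\lesssim\eps^{-2}\bigl(\eps^5+|\theta(\tau)-\theta_1|\bigr)[u]_2 .
\end{equation}

\subsection{The linear equation}

\begin{proposition}[Solving through the crossings]\label{prop:lin}
Let $\theta_0$ be large, let $h$ satisfy \eqref{eq:h}, and let $f$ be an invariant normal field with $\|f\|\le\eps^{15/2}$ for all $\tau$. There are a function $k(\tau)$ and an equivariant map $u$ such that $kZ+\mathcal D_hu=f$ and
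$$
|k|+|k'|\lesssim\eps^{15/2},\qquad\{u\}\lesssim\eps^4,\qquad\|\{u\}\|_{L^2}\lesssim\eps^5 .
$$
\end{proposition}

\begin{proof}
Put $\delta=\eps^{15/2}$. It suffices to find $(k,u)$ with these bounds and $\|kZ+\mathcal D_hu-f\|\le\frac12\delta$, since we can then iterate and sum.

\emph{Step 1: radial equations.}
Let $f_0(\tau)$ be supported in an interval of length two about $\tau_0$, and let $|m|\ge c>0$. We claim that each of the equations
$$
U''+\beta U'+mU=f_0,\qquad\chi''+\beta\chi'+(m+b-2D)\chi=f_0\quad(m\le2D)
$$
has a solution, regular at zero, that is bounded by $Ce^{-c'|\tau-\tau_0|}\|f_0\|_{L^2(d\tau)}$. Here $C$ and $c'>0$ do not depend on $m$ or $\tau_0$.

For the first equation with $m\ge c$, take zero initial data. The energy $U'^2+mU^2$ has derivative $2f_0U'-2\beta U'^2$. For $\tau\ge1$, adding a small multiple of $UU'$ gives uniform exponential decay. For $m\le-c$, take the bounded solution $U_m$. The claim holds for the single value $m=-c$, by the maximum principle and the convergence of $\beta$. The difference $U_m-U_{-c}$ solves the equation with right side $-(m+c)U_{-c}$. We compare it with a smoothing of $e^{-c'|\tau-\tau_0|}$ that is constant near zero.

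The same comparison treats the second equation when $-m$ is large. The remaining values of $m$ form a compact set. If $m>0$, both characteristic roots at infinity have negative real part, and we again take zero initial data. If $m<0$, one root is positive and the other is less than $-\beta_\infty$. Translations of $v'$ give the positive homogeneous solution $\chi_0=r'/\rho^2$ for $m=D$. If $\chi$ is the regular homogeneous solution for $m<0$ with $\chi(0)=1$, Sturm comparison shows that $\chi/\chi_0$ increases. Thus $\chi\gtrsim\rho^{-1}$, so $\chi$ is not the decaying solution. The Green function built from these two solutions proves the claim.

\emph{Step 2: regions with a gap.}
Suppose that $\|f\|\lesssim\delta$ and that $J-\mathcal P_i$ has a gap on the support of $f$. We construct $u$ such that
\begin{equation}\label{eq:gapsol}
\|\mathcal D_hu-\mathcal P_iu-f\|=o(\delta),\qquad\|[u]_2\|_{L^2}\lesssim\delta,\qquad[u]_2\lesssim\eps^{-5/2}\delta .
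\end{equation}
Decompose $f$ by a partition of unity in $\tau$ at unit scale. For the piece at $\tau_0$, put $\theta_1=\theta(\tau_0)$ and project the piece onto the normal bundle of $X_{\theta_1}$. Expand in eigenfunctions of $J-\mathcal P_i$ and of $\Delta_W+2D$. Step~1 gives a preimage under $\mathcal L_{\theta_1}-\mathcal P_i$ whose $L^2$ norm on each slice is $O(\delta e^{-c'|\tau-\tau_0|})$.

Let $\Xi$ be one of the fields defining $\mathcal P_i$. Pairing the equation with $\Xi$ gives
\begin{equation}\label{eq:pair}
(u,\Xi)''+\beta(u,\Xi)'=(f+\mathcal P_iu,\Xi)-(u,J\Xi).
\end{equation}
So $(u,\Xi)'$ satisfies the same exponential bound, and $\mathcal P_iu$ can be treated as part of the right side. We apply Schauder estimates on balls of radius comparable to $\eps$. Integrating them over the slice bounds $\|[u]_2\|_{L^2}$. The pointwise bound loses $\eps^{-5/2}$, since an $\eps$-ball of $L_\theta$ has volume comparable to $\eps^5$.

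Cut off this solution at $|\tau-\tau_0|=\eps^{-1}$. By \eqref{eq:speed} and \eqref{eq:freeze}, unfreezing $\theta$ produces a relative error $O(\eps^3(1+|\tau-\tau_0|))$. Summing over the pieces proves \eqref{eq:gapsol}. The sum satisfies \eqref{eq:pair} up to $o(\delta)$, and $|(u,\Xi)|+|(u,\Xi)'|\lesssim\delta$. It also satisfies the bounds required of $\{u\}$, because $\{u\}\lesssim\eps^{-1}[u]_2$.

Fix a small $\eta<\eta_0/4$. We split $f$ into a part supported in $|\vartheta|\ge\eta/2$ and a part supported in $|\vartheta|\le\eta$. For the first part we use \eqref{eq:gapsol} with $i=1$ and take $k=-(u,Z)$.

\emph{Step 3: a crossing.}
It remains to treat $f$ supported in a single interval $|\vartheta|\le\eta$. There $\eps$ is comparable to a constant and $\beta=\beta_\infty+o(1)$. The implied constants in this step do not depend on $\eta$. Step~2 with $i=2$ gives $u_1$ such that
$$
\mathcal D_hu_1=f+(u_1,Z)Z+g_1K^\perp+o(\delta),\qquad|g_1|+|g_1'|\lesssim\delta .
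$$
To remove $g_1K^\perp$, we solve
$$
a_1'+\beta_\infty a_1=-g_1,\qquad a'+\beta_\infty^{-1}\mu\,a=a_1,
$$
with $a_1=0$ before the support of $g_1$, and with $a=0$ at $\vartheta=0$.

Here the direction of the crossing matters. By Proposition~\ref{prop:gap}(ii), $\mu$ has the sign and the size of $\vartheta$ when $|\vartheta|\ge C\eps^{5/2}$. Since $\theta$ increases, homogeneous solutions for $a$ decay as we move away from the crossing in either direction. The region $|\vartheta|\le C\eps^{5/2}$ has $\tau$-length $O(\eps^{-5/2})$, and $\mu=O(\eps^{5/2})$ on it. Consequently,
$$
|a|\lesssim\frac{\delta}{|\vartheta|+\eps^{5/2}}\le\eps^5,\qquad|a'|\lesssim\delta .
$$
For $|\vartheta|\ge2\eta$, the function $a$ is smaller than any power of $\eps$. We cut it off before $|\vartheta|=3\eta$.

By Proposition~\ref{prop:links}(ii), the $\theta$-derivatives of $\mu$ are $O(\eps^{-2})$. Hence $\mu'a$ and $\mu''a$ are $O(\eps^8)=o(\delta)$, where primes denote $\tau$-derivatives. It follows that $|a''|+|a'''|\lesssim\delta$, so $\{aK^\perp\}\lesssim\eps^5$. We also have
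$$
a''+\beta a'+\mu a=-g_1-\beta_\infty^{-1}(\mu a)'+o(\delta)=-g_1+O(\eta\delta)+o(\delta).
$$
By \eqref{eq:freeze},
$$
\mathcal D_h(aK^\perp)=-g_1K^\perp+f_1+O(\eta\delta)+o(\delta),\qquad f_1=a\,(JK^\perp-\mu K^\perp).
$$
Proposition~\ref{prop:gap}(ii) gives $\|f_1\|\lesssim\delta$, and $(f_1,K^\perp)=0$ by the definition of $\mu$.

Apply Step~2 with $i=2$ to $-f_1$. Call the result $u_2$, and put $g_2=(u_2,K^\perp)$. Then \eqref{eq:pair} reads
$$
g_2''+\beta g_2'-(K^\perp,K^\perp)\,g_2=O(\eta\delta)+o(\delta).
$$
The function $g_2$ has compact support. The maximum principle and one integration give $|g_2|+|g_2'|=O(\eta\delta)+o(\delta)$. Thus
$$
u=u_1+aK^\perp+u_2,\qquad k=-(u_1+u_2,Z)
$$
solve the equation up to $O(\eta\delta)+o(\delta)$. The solutions for different crossings have disjoint supports. We choose $\eta$ small and then $\theta_0$ large.
\end{proof}

\subsection{Proof of Theorems A and B}

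Let $\mathcal K$ be the set of pairs $(h,u)$ such that $h$ satisfies \eqref{eq:h}, $u$ is equivariant, and
$$
\{u\}\le\eps^{39/10},\qquad\|\{u\}\|_{L^2}\le\eps^{49/10}\qquad\text{for all }\tau .
$$
This set is convex and compact in $C^0_{\mathrm{loc}}\times C^2_{\mathrm{loc}}$. To $(h,u)\in\mathcal K$ we assign the set of all $(\tilde h,\tilde u)\in\mathcal K$ with
$$
\tilde hZ+\mathcal D_h\tilde u=hZ+\mathcal D_hu-\mathcal H(h,u),
$$
where $Z$ is evaluated along the function $\theta(\tau)$ determined by $h$. These sets are convex, and the correspondence has closed graph. By \eqref{eq:taylor} and Proposition~\ref{prop:links}(iii), the right side has norm
$$
O\bigl(\eps^{15/2}+\eps^9+\eps^{-1+39/10+49/10}\bigr)=O(\eps^{15/2}).
$$
For large $\theta_0$, Proposition~\ref{prop:lin} shows that the assigned sets are nonempty.

The Kakutani--Fan theorem \cite{Fan} states that a correspondence with closed graph and nonempty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point. At a fixed point, $\mathcal H(h,u)=0$. The image $\Sigma_0$ of \eqref{eq:X} is then $W$-minimal, and it is smooth by elliptic regularity.

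The map $X_{\theta(\tau)}$ is an embedding, with tubular radius at least a constant times $\rho\eps$. Since $\{u\}=o(\eps)$, the submanifold $\Sigma_0$ is embedded and lies in $V^\circ\times\R^{D+1}$. It is proper because $\rho\to\infty$. Proposition~\ref{prop:real} now gives a properly embedded minimal submanifold $\Sigma$ of dimension $n=2D+1$, with the topology stated in Theorem~B. The links have bounded weighted area. The volume of $\{\tau\le\tau_1\}$ is therefore $O(\int_0^{\tau_1}\rho^n\,d\tau)=O(\rho(\tau_1)^n)$, which gives Euclidean volume growth.

Let $C_\theta$ be the closure of the realization of the cone
$$
\{(\rho X,v):\rho>0,\ X\in Y_\theta,\ |v|=\rho\},
$$
and define $\Theta$ by $\Theta(\rho(\tau))=\theta(\tau)$. Since $\log\rho\asymp\tau$ for large $\tau$, the estimate \eqref{eq:log} gives $\Theta(R)\asymp\log\log R$. Suppose that $R_i\to\infty$ and $\Theta(R_i)\to\theta$ modulo $4\pi$. A fixed annulus in $R_i^{-1}\Sigma$ corresponds to an interval of bounded length in $\tau$, on which $\theta'$ and $\{u\}$ tend to zero. Proposition~\ref{prop:links}(ii) and the volume bound show that $R_i^{-1}\Sigma\to C_\theta$. The multiplicity is one because the realization is injective.

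The function $\Theta$ is continuous and unbounded, so every $C_\theta$ occurs. Every sequence $\Theta(R_i)$ has a subsequence converging modulo $4\pi$, so no other cone occurs. On the unit link of $C_\theta$, the block $w_j^+$ has squared norm $t_j(\theta)/4$. These three numbers determine $\theta$ modulo $2\pi$. This proves Theorem~B, and Theorem~A follows.\qed

\appendix
\section{Estimates for the profile equation}\label{app}

We prove Lemma~\ref{lem:shoot}. Let $\tilde g=g-\lambda\langle P,\dot P_\theta\rangle$, regarded as a function of $(s,\alpha,P)$. Let $\ell$ be the square root in \eqref{eq:area}, and put $m=\ell^{-1}e^{\tilde g}\sin^4s\cos^22\alpha$. If $\Gamma$ denotes the Christoffel symbols of $G$, the Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
\begin{aligned}
(m\alpha'\sin^2s)'&=m\ell^2(\partial_\alpha\tilde g-4\tan2\alpha),\\
(mP')'&=m\bigl(\ell^2G^{-1}\partial_P\tilde g-\Gamma(P',P')\bigr).
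\end{aligned}
\end{equation}
We fix a large $M$ and a small $s_0$, and consider the ranges $s\le M\eps$, $M\eps\le s\le s_0$ and $s\ge s_0$.

\paragraph{The cap region.}
After magnification, the initial value problem at the wall depends smoothly on all parameters, including $\eps$ at $\eps=0$. This is the usual singular initial value problem for invariant minimal submanifolds \cite{Hsiang}, solved by contraction in its integrated form. At $\eps=0$ its solution is the cap. Hence the magnified submanifold converges smoothly to the cap on $s\le M\eps$.

On this region $y=O_M(\eps^2)$. The function $P$ solves $\Delta_WP=\mathcal F(y,P)+O(\lambda)$, where $\mathcal F$ is smooth, $\sigma$-equivariant, and zero at every $(0,P_\theta)$. Integrating from the wall, we obtain
$$
|\nabla P^o|=O_M(\eps^3),\qquad|\nabla P^e|=O_M(\eps^5).
$$
Thus $P^o=\eps^{5/2}(p^o+o(1))$ and $P^e-P_\theta=\eps^5(p^e+o(1))$ at $s=M\eps$.

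\paragraph{The conical region.}
Let a dot denote $s\partial_s$, and put $n=|\alpha|+|\dot\alpha|$. Suppose that $n$ and $|P-P_\theta|$ are small and $|P'|\le s$. Then $m\asymp s^4$. By the symmetry $\sigma$ and Lemma~\ref{lem:match}(i), the equations \eqref{eq:EL} take the form
\begin{equation}\label{eq:sys}
\begin{aligned}
\ddot\alpha+5\dot\alpha+8\alpha&=O(n^3+sn+s^2|P^o|),\\
m^{-1}(m(P^o)')'&=O(N),\qquad N=|P^o|+|(P^o)'|+s^2|\alpha|,\\
m^{-1}(m(P^e)')'&=O\bigl(|P^e-P_\theta|+|(P^e)'|+|\lambda|+N^2\bigr).
\end{aligned}
\end{equation}
Define the complex function $\fa(s)$ by
$$
(\alpha,\dot\alpha)=\eps^{5/2}\operatorname{Re}\Bigl(\fa(s)\,s^{-5/2+\ii\omega}\bigl(1,-\tfrac52+\ii\omega\bigr)\Bigr).
$$
At $s=M\eps$, it differs from $\fa_0\eps^{-\ii\omega}$ by a quantity that tends to zero if we let $\eps\to0$ and then $M\to\infty$.

Take $C_1=2(1+|\fa_0|+|p^o|+|p^e|)$. Assume that on an interval starting at $M\eps$ we have
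$$
|\fa|\le C_1,\qquad|P^o|+|(P^o)'|\le C_1\eps^{5/2},\qquad|P^e-P_\theta|+s^{1/2}|(P^e)'|\le C_1\eps^5 .
$$
Then $N\lesssim\eps^{5/2}s^{-1/2}$. Variation of constants in the first line of \eqref{eq:sys}, and integration of the other two lines, give
\begin{gather*}
|\dot\fa|\lesssim(\eps/s)^5+s,\\
|(P^o)'|\lesssim\eps^{5/2}s^{1/2}+O_M\bigl(\eps^3(\eps/s)^4\bigr),\qquad
|(P^e)'|\lesssim\eps^5+O_M\bigl(\eps^5(\eps/s)^4\bigr).
\end{gather*}
In particular, $\fa$ changes by $O(M^{-5}+s)$. For $M$ large and $s_0,\eps$ small, all three assumed bounds improve. They therefore hold up to $s_0$. On $[s_0,2]$ the equations are regular, and the bounds persist. This proves (a).

Divide the odd variables by $\eps^{5/2}$ and $P^e-P_\theta$ by $\eps^5$. Any subsequential limit solves the equations in (b). The last estimates, with $M\to\infty$, identify its amplitude and its values at $s=0$. These data determine the limit, which proves (b).

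Derivatives in $\log s$ are estimated from the equations. The structure \eqref{eq:sys} holds for every $\theta$, with smooth coefficients. A derivative in the parameters therefore satisfies a linear system of the same form, whose inhomogeneous terms are products of lower derivatives obeying the bounds above. The same integrations give (a) and (b) for all derivatives, by induction on the order.

\paragraph{Eigenfields.}
A field $u$ as in (c) is determined by its value at the wall. Write its component normal to the cap as $\eps^{-3/2}u_0$ and its $P$ component as $u_1$, and normalize so that $|u_0|+|u_1|=1$. The operator $J$ differs from the linearization of \eqref{eq:EL} by lower order terms with coefficients $O(\eps^5)$.

On the magnified cap region, $\eps^{3/2}u$ converges to $u_0$ times the dilation field of the cap. The source in the equation for the $P$ component is $O_M(\eps^{-1/2})$. That component is thus $u_1+o(1)$, with gradient $o(1)$.

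For $s\ge M\eps$, represent $u$ by a variation $(\hat\alpha,\hat P)$ of the graph, and put $\hat n=|\hat\alpha|+|s\hat\alpha'|$. Linearizing \eqref{eq:EL} and using $|P'|\lesssim\eps^{5/2}$, we get
\begin{align*}
\bigl((s\partial_s)^2+5s\partial_s+8\bigr)\hat\alpha&=O\bigl((n^2+s)\hat n+|\hat P|+|\hat P'|\bigr),\\
m^{-1}(m\hat P')'&=O\bigl(|\hat P|+|\hat P'|+s^{3/2}\hat n\bigr).
\end{align*}
The eigenvalue term is included in these errors. The preceding integrations bound $s^{5/2}\hat n+|\hat P|+s^{1/2}|\hat P'|$, so $|u|\lesssim s^{-3/2}$. They also show that $\hat P$ and the amplitude of $\hat\alpha$ change by $O(M^{-5}+s)+o(1)$.

A subsequence therefore converges to a Jacobi field of $Y_\theta$ with $\hat P(0)=\lim u_1$. Dilating the cap differentiates $\fa_0\eps^{5/2-\ii\omega}$ in $\log\eps$. Hence the limiting amplitude is a fixed nonzero real multiple of $\lim u_0\,(\frac52-\ii\omega)\fa_0\eps^{-\ii\omega}$. The limit is nonzero because $|u_0|+|u_1|=1$. This proves (c).\qed

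\begingroup\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\bibitem{Alencar} H. Alencar, \emph{Minimal hypersurfaces of $\R^{2m}$ invariant by $SO(m)\times SO(m)$}, Trans. Amer. Math. Soc. \textbf{337} (1993), 129--141.
\bibitem{AA} W. K. Allard and F. J. Almgren, Jr., \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. \textbf{113} (1981), 215--265.
\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.
\bibitem{CL} T. C. Collins and Y. Li, \emph{Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. \textbf{33} (2023), 376--420.
\bibitem{DZ} Q. Ding and L. Zhang, \emph{Integrability of Lawson--Osserman cone and its applications}, arXiv:2605.24916.
\bibitem{Fan} K. Fan, \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{38} (1952), 121--126.
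\bibitem{Fano} U. Fano, \emph{Effects of configuration interaction on intensities and phase shifts}, Phys. Rev. \textbf{124} (1961), 1866--1878.
\bibitem{Hsiang} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. \textbf{118} (1983), 61--73.
\bibitem{HL} W.-Y. Hsiang and H. B. Lawson, Jr., \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. \textbf{5} (1971), 1--38.
\bibitem{HM} J. E. Hutchinson and M. Meier, \emph{A remark on the nonuniqueness of tangent cones}, Proc. Amer. Math. Soc. \textbf{97} (1986), 184--185.
\bibitem{Kolar} J. Kol\'a\v r, \emph{Non-unique conical and non-conical tangents to rectifiable stationary varifolds in $\R^4$}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 1875--1909.
\bibitem{MW} W. H. Meeks III and M. Wolf, \emph{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. \textbf{20} (2007), 441--465.
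\bibitem{Simon83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.
\bibitem{Simon85} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. \textbf{1161}, Springer, 1985, 206--277.
\bibitem{Simon94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. \textbf{2} (1994), 1--33.
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem{Vel} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{21} (1994), 595--628.
\bibitem{White} B. White, \emph{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. \textbf{26} (1992), 125--129.
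\bibitem{Zhang} Y. Zhang, \emph{Common-source assembly for spherical minimal immersions}, arXiv:2611.00984.
\bibitem{ZhangMMP} Y. Zhang, \emph{Minimal products via weighted spheres}, arXiv:2609.24886.
\end{thebibliography}
\endgroup
\end{document}
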